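\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qn}[thm]{Question}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Tor}{\textup{Tor}}
\newcommand{\gl}{\textup{gl}}
\newcommand{\sma}{\wedge}
\newcommand{\ra}{\longrightarrow}

\title{The higher topological Hochschild homology of $\F_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use square-zero extensions of the sphere spectrum to compute the homotopy ring of $X \otimes H\F_p$, for every prime $p$ and every connected complex $X$ of finite type. It depends only on the mod $p$ Betti numbers of $X$. In particular, Veen's splitting of the iterated topological Hochschild homology of $\F_p$ holds for tori of all dimensions. We also show that the homotopy fixed points of the $n$-torus acting on $T^n \otimes H\F_p$ have chromatic height exactly $n-1$.
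\end{abstract}

\maketitle

\parskip 0ex
\tableofcontents
\parskip 2ex

\section{Introduction.}

After a single suspension, the torus $T^n$ falls apart into a wedge of spheres. No homology theory can therefore distinguish it from a wedge with $\binom nm$ spheres in each dimension $m \geq 1$.

Homology has a multiplicative analogue, the tensor $X \otimes R$ of a space $X$ with an $E_\infty$ ring spectrum $R$. It is also called the Loday construction, or higher topological Hochschild homology, because $S^1 \otimes R$ is $THH(R)$ and $T^n \otimes R$ is its $n$-fold iterate. We are concerned with whether this finer construction can distinguish the torus from the wedge in the basic case
\[ L(X) = X \otimes H\F_p. \]
The values on spheres are known. B\"okstedt showed that $B_1 = \pi_* L(S^1)$ is a polynomial ring $\F_p[\mu]$ with $|\mu| = 2$ \cite{bok}. The rings $B_m = \pi_* L(S^m)$ are then given by the recursion
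\[ B_{m+1} \cong \Tor^{B_m}(\F_p,\F_p), \]
graded by total degree. This is due to Basterra and Mandell; see \cite{veen,blprz} for a range of $m$ and \cite{dlr} for a proof in general. We show that these rings determine all the others.

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $X$ be a connected CW complex with finitely many cells in each dimension, and put $b_m = \dim H_m(X;\F_p)$. There is an isomorphism of graded $\F_p$-algebras
\[ \pi_*(X \otimes H\F_p) \cong \bigotimes_{m \geq 1} B_m^{\otimes b_m}. \]
\end{thm}

\begin{cor}\label{cor:torus}
For every prime $p$ and every $n \geq 1$,
\[ \pi_*(T^n \otimes H\F_p) \cong \bigotimes_{m=1}^n B_m^{\otimes \binom nm}. \]
\end{cor}

Veen proved Corollary \ref{cor:torus} for $n \leq p$ when $p \geq 5$, and for $n \leq 2$ when $p = 3$, by means of multifold Hopf algebras and degree arguments \cite{veen}. His work left the problem of whether the splitting continues for all $n$. It also led to the broader problem of deciding for which $R$ the construction $X \otimes R$ depends only on $\Sigma X$. This is so for Thom spectra of infinite loop maps \cite{sch}, but Dundas and Tenti showed that it fails for $\Q[t]/t^2$, already on $T^2$ \cite{dt}. More examples of each kind appear in \cite{hklrz,lr}. The usual description of $H\F_p$ as a Thom spectrum involves only a two-fold loop map, and as far as we know the problem for $H\F_p$ has remained open. Theorem \ref{thm:main} shows that the homotopy ring of $L(X)$, and hence its homotopy type as a spectrum, is a stable invariant of $X$. We make no such claim for its $E_\infty$ structure.

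Our method has some resemblance to Malkiewich's treatment of the dual circle \cite{mal}. Following a theorem of Lazarev \cite{laz}, he uses a suspension coordinate to trade a ring spectrum for a strict square-zero extension of the sphere, and then calculates on the square-zero side. We use square-zero extensions twice. First, the suspension of $THH(\F_p)$ in augmented algebras is a strict square-zero extension, as observed in \cite{dlr}. Consequently every generator of every $B_m$ is detected by a map to a square-zero extension of $H\F_p$. Second, these extensions come from the sphere. This allows us to spread such a map out along the diagonal of $X$, and so obtain a derivation of $L(X)$ with values in $L(X)$ itself. The resulting partial derivatives exclude every unexpected relation, except among the $p$th powers of the B\"okstedt classes.

It is also remarked in \cite{mal} that the diagonal of a suspension cannot be trivialized equivariantly, because it carries the Steenrod operations. These operations also appear in our remaining ingredient, the Tate-valued Frobenius, which shows that the B\"okstedt classes satisfy no relations at all.

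The interest in tori comes from iterated algebraic $K$-theory. The $n$-fold iterate $K^{(n)}(R)$ has a trace map to $(T^n \otimes R)^{hT^n}$, and one goal of the program in \cite{bcd,cdd} is to see $n$ steps of chromatic redshift in the target. The test case is the following; see \cite{rognes,veen}.

\begin{qn}\label{q:redshift}
Does $(T^n \otimes H\F_p)^{hT^n}$ detect $v_{n-1}$, and all of its powers, for every $n$?
\end{qn}

Veen showed that $v_{n-1}$ itself is nonzero in the connective Morava $K$-theory $k(n-1)$ of this ring, in the range of $n$ and $p$ given above. Redshift for $K^{(n)}(\F_p)$ has since been established \cite{yuan,bsy}, but that does not answer Question \ref{q:redshift}, because $K$-theory is the source of the trace. We give a complete answer.

\begin{thm}\label{thm:height}
For every prime $p$, every $n \geq 1$ and every $h \geq 0$,
\[ K(h)_*\left((T^n \otimes H\F_p)^{hT^n}\right) \neq 0 \quad \textup{if and only if} \quad h \leq n-1. \]
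\end{thm}

\begin{cor}\label{cor:powers}
For every prime $p$ and every $n \geq 2$, the unit map
\[ \F_p[v_{n-1}] \ra k(n-1)_*\left((T^n \otimes H\F_p)^{hT^n}\right) \]
is injective.
\end{cor}

Here too the essential point is the independence of the B\"okstedt classes. This time we arrange for it to hold in an equivariant algebra over $L(T^n)$ with even homotopy groups. The use of Wilson spaces to make $THH$ even is taken from Hahn, Raksit and Wilson \cite{hrw}, and the passage to an even ring in order to detect $v_n$ from Hahn and Wilson \cite{hw}. The classes that do the detecting are the Rognes classes of \cite{veen}.

Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}, apart from the statement about B\"okstedt classes, which is proved in section \ref{sec:frob}. Section \ref{sec:review} collects some standard facts about even ring spectra. We use them in section \ref{sec:height} to prove Theorem \ref{thm:height} and Corollary \ref{cor:powers}.

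\section{Proof of Theorem \ref{thm:main}.}\label{sec:main}

Unless otherwise stated, ring spectra and their maps are $E_\infty$, and all constructions are formed in the $\infty$-categorical sense \cite{ha}. We write $k = H\F_p$ and $R_* = \pi_* R$, and take homology with $\F_p$ coefficients. A $k$-algebra $A$ is \emph{connected} if it is connective and $A_0 = \F_p$. Truncation then gives an augmentation $A \to k$.

The ring $X \otimes R$ is the colimit of the constant diagram on $X$ with value $R$. So a ring map out of $X \otimes R$ is a family of ring maps out of $R$, parametrized by $X$. When $X$ is based and connected, $L(X)$ is a connected $k$-algebra. Since $L$ preserves colimits, we have
\begin{align*}
L(X \times Y) &\simeq X \otimes L(Y), & L(X \vee Y) &\simeq L(X) \sma_k L(Y), \\
L(X/Y) &\simeq k \sma_{L(Y)} L(X), & L(\Sigma X) &\simeq k \sma_{L(X)} k.
\end{align*}
We will analyze $L(X)$ in terms of $L(Y)$ and $L(X/Y)$ by a form of the Leray--Hirsch theorem.

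\begin{lem}\label{lem:lh}
Let $A$ be a connected $k$-algebra, $M$ a connective $A$-module, and $C = \pi_*(k \sma_A M)$. Suppose we are given a linear section of $M_* \to C$ in degrees less than $d \leq \infty$, and let
\[ \alpha: A_* \otimes C_{<d} \ra M_* \]
be its $A_*$-linear extension.
\begin{enumerate}
\item If $d = \infty$ then $\alpha$ is an isomorphism.
\item If $d < \infty$ and $\alpha$ is injective in degree $d-1$, then $M_d \to C_d$ is surjective.
\end{enumerate}
In particular, if $A_*$ and $C$ are concentrated in even degrees then $M_* \to C$ is surjective and $M_* \cong A_* \otimes C$.
\end{lem}

\begin{proof}
Realize $\alpha$ by a map $F \to M$ from a free $A$-module, with cofiber $Q$. Then $\pi_*(k \sma_A Q) = C_{\geq d}$. The lowest nonzero homotopy group of a connective $A$-module is unchanged by $k \sma_A -$. So $Q$ is contractible if $d = \infty$, and otherwise $Q_d = C_d$. The exact sequence $M_d \to Q_d \to F_{d-1} \to M_{d-1}$ gives (2). The last statement follows by induction on $d$.
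\end{proof}

For $r \geq 1$, let
\[ N_r = \Sph \vee S^r \]
be the trivial square-zero extension of the sphere spectrum by $S^r$. For any ring $R$, the smash product $R \sma N_r$ is the trivial square-zero extension of $R$ by $\Sigma^r R$. Its homotopy ring is $R_*[\epsilon]/\epsilon^2$ with $|\epsilon| = r$.

Every strictly commutative differential graded $\F_p$-algebra has an underlying $k$-algebra. We call a $k$-algebra \emph{strict} if it is equivalent to one that arises in this way from an algebra with zero differential.

\begin{lem}\label{lem:sqz}
Let $A$ be a connected $k$-algebra whose homotopy in positive degrees is a vector space $V$ in a single degree $r$. Then $A$ is strict, and is equivalent to the trivial square-zero extension $k \vee \Sigma^r HV$.
\end{lem}

\begin{proof}
The free $k$-algebra on $\Sigma^r HV$ maps to $A$. Its summands of weight at least two are $2r$-connective, so the map identifies $A$ with the $r$th Postnikov truncation of the free algebra. Hence $A$ is determined by $r$ and $V$. The strict algebra $\F_p \oplus V$ and the trivial square-zero extension both satisfy the hypothesis.
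\end{proof}

We include the short calculation for spheres (cf. \cite{dlr}), because we need the strictness as well as the homotopy groups.

\begin{prop}\label{prop:spheres}
For $m \geq 2$ the $k$-algebra $L(S^m)$ is strict, and $B_m \cong \Tor^{B_{m-1}}(\F_p,\F_p)$. This ring is a tensor product of exterior algebras $\Lambda(x)$ on odd-degree generators and truncated algebras $\F_p[x]/x^p$ on even-degree generators. The generators have degree at least $3$, and there are finitely many in each degree.
\end{prop}

\begin{proof}
The K\"unneth spectral sequence for $k \sma_{L(S^1)} k$ shows that $B_2 = \Lambda(x)$ with $|x| = 3$. By Lemma \ref{lem:sqz}, $L(S^2)$ is the strict square-zero extension $k \sma N_3$.

Assume the result for $m$. The two kinds of tensor factor in $B_m$ have the following resolutions of $\F_p$ by strictly commutative algebras, where $\Gamma$ denotes divided powers \cite{tate}:
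\[ \Lambda(x) \otimes \Gamma(y), \ \ dy = x; \qquad\quad \F_p[x]/x^p \otimes \Lambda(y) \otimes \Gamma(z), \ \ dy = x, \ dz = x^{p-1}y. \]
The tensor product $P$ of these resolutions is semifree as a $B_m$-module, so $\F_p \otimes_{B_m} P$ represents the $k$-algebra $k \sma_{L(S^m)} k$. Its differential is zero. Finally, a divided power algebra $\Gamma(z)$ is the tensor product of the truncated algebras on the classes $\gamma_{p^i}(z)$.
\end{proof}

\begin{df}
A \emph{tangent vector} of degree $r \geq 1$ on $L(X)$ is a map of ring spectra
\[ \delta: L(X) \ra k \sma N_r \]
over $k$. We also write $\delta$ for the induced functional $\pi_r L(X) \to \F_p$, which vanishes on decomposables.
\end{df}

If $X$ is a finite wedge of $m$-spheres, then the generators of $\pi_* L(X)$ have a dual family of tangent vectors. For $m = 1$ we obtain these by truncating to degree two and applying Lemma \ref{lem:sqz}. For $m \geq 2$ we take the strict model, project it onto $\F_p[x]/x^2$ for each generator $x$, and apply Lemma \ref{lem:sqz} to the target.

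\begin{lem}\label{lem:extend}
Let $f: Y \to X$ be a map of based connected complexes.
\begin{enumerate}
\item If $f$ is injective on homology, every tangent vector on $L(Y)$ extends to $L(X)$.
\item If $f$ is an isomorphism on homology, then $L(f)$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
The space of sections of $k \sma N_r \to k$ is $\Omega^\infty \Sigma^r \mathcal D$, where $\mathcal D$ is the $k$-linear dual of the cotangent complex of $k$ over $\Sph$ (\cite{bas}, \cite[\S 7.3]{ha}). The homotopy classes of tangent vectors on $L(X)$ therefore form the unreduced cohomology group $\mathcal D^r(X)$. Since $\mathcal D$ is a $k$-module, this is naturally a product of mod $p$ cohomology groups of $X$, and (1) follows.

For (2), let $Z$ be the mapping cone of $f$. Then $\mathcal D^r(Z) = \mathcal D^r(*)$, so every tangent vector on $L(Z)$ factors through $L(*) = k$ and vanishes on $\pi_r$. On the other hand, if $L(Z)$ had a lowest nonzero homotopy group in positive degree $r$, then truncation and Lemma \ref{lem:sqz} would give a tangent vector that is nonzero on it. So $k \sma_{L(Y)} L(X) \simeq L(Z) \simeq k$, and Lemma \ref{lem:lh} applies.
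\end{proof}

The next proposition is the heart of the argument.

\begin{prop}\label{prop:translate}
For every tangent vector $\delta$ of degree $r$ on $L(X)$, there is a derivation $D$ of the graded ring $\pi_* L(X)$, lowering degree by $r$, which agrees with $\delta$ on $\pi_r L(X)$.
\end{prop}

\begin{proof}
The functor $X \otimes -$ preserves smash products, since they are coproducts of ring spectra. Using the diagonal of $X$ and the collapse $X \otimes N_r \to N_r$, we form the ring map
\begin{multline*}
\Phi: L(X) \overset{\Delta}\ra L(X \times X) \simeq X \otimes L(X) \overset{X \otimes \delta}\ra X \otimes (k \sma N_r) \\
\simeq L(X) \sma (X \otimes N_r) \ra L(X) \sma N_r.
\end{multline*}
If we follow $\Phi$ by the augmentation of $N_r$, we get $L$ applied to the diagonal followed by the first projection, which is the identity. So on homotopy groups $\Phi(a) = a + \epsilon D(a)$, and $D$ is a derivation because $\epsilon^2 = 0$. If we instead follow $\Phi$ by the augmentation of $L(X)$, we get $L$ applied to the diagonal and the second projection, followed by $\delta$. This is $\delta$, so $D = \delta$ in degree $r$.
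\end{proof}

\begin{rmk}
It matters that the target of $\delta$ has the form $k \sma N$. For the ring $R = \Q[t]/t^2$ of \cite{dt}, the square-zero extension of $R$ by a shift of its residue field does not have the form $R \sma N$, and the construction is not available.
\end{rmk}

Each based loop $S^1 \to X$ carries $\mu$ to an element of $\pi_2 L(X)$, which we call its \emph{B\"okstedt class}. We postpone the proof of the following statement to section \ref{sec:frob}.

\begin{prop}\label{prop:indep}
If a finite set of loops in a connected complex $X$ is linearly independent in $H_1(X)$, then its B\"okstedt classes are algebraically independent in $\pi_* L(X)$.
\end{prop}

Fix loops that form a basis of $H_1(X)$, with B\"okstedt classes $\mu_1,\ldots,\mu_b$. A \emph{coordinate family} in $\pi_* L(X)$ consists of the $\mu_i$ together with homogeneous elements of degree at least $3$, finitely many in each degree, subject to one condition: every nontrivial linear combination of the members of a given degree is nonzero under some tangent vector. A monomial in the members is \emph{admissible} if each odd-degree member has exponent at most $1$, and each even-degree member other than the $\mu_i$ has exponent at most $p-1$.

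The next argument is familiar from the theory of differentiably simple algebras \cite{harper}.

\begin{lem}\label{lem:coord}
Suppose we are given a coordinate family in $\pi_* L(X)$.
\begin{enumerate}
\item The admissible monomials are linearly independent.
\item Suppose they also span. If $x$ is homogeneous, and either $|x|$ is even or $p = 2$, then $x^p = f^p$ for some $f \in \F_p[\mu_1,\ldots,\mu_b]$ of degree $|x|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_1,\ldots,x_s$ be the members up to some fixed degree, listed in order of degree. By Proposition \ref{prop:translate}, and after taking $\F_p$-linear combinations, there are derivations $D_i$ of degree $-|x_i|$ with $D_i x_j = \delta_{ij}$ whenever $|x_j| = |x_i|$. We also have $D_i x_j = 0$ when $|x_j| < |x_i|$. So the matrix $(D_i x_j)$ is triangular with ones on the diagonal. Multiplying by its inverse over $\pi_* L(X)$, we get derivations $\partial_i$ with $\partial_i x_j = \delta_{ij}$ for all $i$ and $j$. They act on polynomial expressions in the $x_j$ as the formal partial derivatives.

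Let $P$ be a formal linear combination of admissible monomials. Its partial derivatives are again such combinations, and they are all formally zero only if $P \in \F_p[\mu_1^p,\ldots,\mu_b^p]$.

For (1), take a nonzero homogeneous $P$ of least degree that vanishes in $\pi_* L(X)$. Its partial derivatives vanish there as well, so they are formally zero. Then $P$ is a relation among the $\mu_i$, which contradicts Proposition \ref{prop:indep}. For (2), write $x^p = P$. Every derivation kills $x^p$, so by (1) the partial derivatives of $P$ are formally zero. Hence $P$ lies in $\F_p[\mu_1^p,\ldots,\mu_b^p]$ and is the $p$th power of a polynomial in the $\mu_i$.
\end{proof}

We now turn to the complex $X$ of Theorem \ref{thm:main}, which we may assume has a single $0$-cell. For each $m \geq 1$, choose a set of $m$-cells that spans a complement to the boundaries in the mod $p$ cellular chain group. Let $X_m$ be the union of these cells with the $(m-1)$-skeleton. Then $X$ is the increasing union of the $X_m$, and $H_*(X_m)$ maps isomorphically onto $H_{\leq m}(X)$.

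The quotient $X_m/X_{m-1}$ has dimension at most $m$, and its reduced homology is $H_m(X)$, in degree $m$. We map it to a wedge of $b_m$ copies of $S^m$ by collapsing its $(m-1)$-skeleton, and then applying an integer matrix that lifts a projection of the $m$-chains onto the $m$-cycles. This map is an isomorphism on homology, so Lemma \ref{lem:extend} gives
\begin{equation}\label{eq:layer}
L(X_m/X_{m-1}) \simeq L\Big(\bigvee^{b_m} S^m\Big), \qquad \pi_* L(X_m/X_{m-1}) \cong B_m^{\otimes b_m}.
\end{equation}

We will construct compatible algebra isomorphisms
\begin{equation}\label{eq:stage}
\bigotimes_{j=1}^m B_j^{\otimes b_j} \overset\cong\ra \pi_* L(X_m)
\end{equation}
which take the standard generators to a coordinate family. The space $X_1$ is a wedge of $b_1$ circles, so the case $m = 1$ is immediate. Let $m \geq 2$, and assume that \eqref{eq:stage} has been constructed for $m-1$. We refer to the images in $\pi_* L(X_m)$ of the generators chosen so far as the old generators.

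We claim that
\begin{equation}\label{eq:onto}
\pi_* L(X_m) \ra \pi_* L(X_m/X_{m-1})
\end{equation}
is surjective. Assume this in degrees less than $d$, and lift the generators of the target in those degrees. Call the lifts the new generators. The old and new generators together form a coordinate family. Indeed, by \eqref{eq:layer} there are tangent vectors dual to the new generators that factor through $L(X_m/X_{m-1})$, and these kill the old generators. So they detect any linear combination that involves a new generator. A nontrivial combination of old generators is detected by a tangent vector on $L(X_{m-1})$, which extends to $L(X_m)$ by Lemma \ref{lem:extend}.

The admissible monomials in the new generators define a section of \eqref{eq:onto} below degree $d$. Apply Lemma \ref{lem:lh} with $A = L(X_{m-1})$ and $M = L(X_m)$. The map $\alpha$ carries a basis to distinct admissible monomials in the old and new generators, so it is injective by Lemma \ref{lem:coord}(1). Hence \eqref{eq:onto} is surjective in degree $d$, and the claim follows by induction on $d$.

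We may now lift all of the generators. We obtain a coordinate family whose admissible monomials are a basis, by Lemma \ref{lem:lh}(1). It remains to arrange the relations. If $p$ is odd, the odd-degree generators already square to zero. For every other new generator $x$, Lemma \ref{lem:coord}(2) gives a polynomial $f$ in the $\mu_i$ with
\[ (x - f)^p = 0. \]
The $\mu_i$ map to zero under \eqref{eq:onto}, so $x - f$ is another lift of the same generator. With these lifts the map \eqref{eq:stage} is a homomorphism of algebras. Since the preceding argument applies to any choice of lifts, it is an isomorphism, and the generators form a coordinate family.

Finally, $\pi_* L(X)$ is the colimit of the rings $\pi_* L(X_m)$. This proves Theorem \ref{thm:main}, and Corollary \ref{cor:torus} is the case $X = T^n$.

\section{B\"okstedt classes and the Tate-valued Frobenius.}\label{sec:frob}

We need B\"okstedt's theorem in its homological form. Let $\bar\tau_j$ be the conjugate Milnor generator of degree $2p^j - 1$ in the dual Steenrod algebra $H_* k$. When $p = 2$ we use this symbol for $\bar\xi_{j+1}$. The map $S^1_+ \sma k \to L(S^1)$ and the fundamental class of the circle give an operator $\sigma: H_* k \to H_{*+1} L(S^1)$. The class $\mu$ may be chosen so that, identifying it with its Hurewicz image,
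\begin{equation}\label{eq:bok}
\sigma \bar\tau_j = \mu^{p^j} \qquad \textup{for all } j \geq 0.
\end{equation}
See \cite{bok} or \cite[\S 5]{ar}. For a $k$-module $M$, we write
\[ \lambda: H_* M \ra M_* \]
for the map induced by the action of $k$. It is a left inverse to the Hurewicz map, and is natural for $k$-linear maps.

Let $R$ be a $k$-algebra with trivial $C_p$-action. Let $x \in H^1(BC_p)$ and $t \in H^2(BC_p)$ be the standard generators, with $t = x^2$ when $p = 2$. The Tate construction $R^{tC_p}$ is the localization $R^{BC_p}[t^{-1}]$. It is an $R$-algebra, and its homotopy classes are Laurent series in the classes $t^i$ and $xt^i$, with coefficients in $R_*$. The \emph{leading term} of such a series is the term of lowest cohomological degree in $x$ and $t$.

Besides the algebra structure map, there is a second natural ring map, the Tate-valued Frobenius \cite[\S IV.1]{ns}
\[ \varphi: R \ra (R^{\sma p})^{tC_p} \ra R^{tC_p}. \]
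Its first leg is the Tate diagonal, which on a suspension spectrum is induced by the diagonal of the space. For $R = k$, the components of $\varphi$ in the $k$-linear splitting of $k^{tC_p}$ are the Steenrod operations \cite[IV.1.15]{ns}. In particular, the component $k \to \Sigma k$ is a unit multiple of the Bockstein, so that
\begin{equation}\label{eq:bockstein}
\lambda \varphi_* (\bar\tau_0) = c\, x t^{-1} \qquad \textup{for some } c \in \F_p^\times.
\end{equation}

\begin{lem}\label{lem:leading}
If $y \in R_2$ and $y^p \neq 0$, then the leading term of $\varphi(y)$ is $\pm y^p t^{p-1}$.
\end{lem}

\begin{proof}
By naturality of the Tate diagonal, $\varphi(y)$ comes from the class in $\pi_2 R^{BC_p}$ of the $C_p$-equivariant composite
\[ S^2 \overset\Delta\ra (S^2)^{\sma p} \overset{y^{\sma p}}\ra R^{\sma p} \ra R. \]
Here $(S^2)^{\sma p}$ is the sphere of the complex regular representation. Under the Thom isomorphism, the last two maps give an element of $\pi_{2p} R^{BC_p}$ with constant term $y^p$. Restriction along $\Delta$ multiplies it by the Euler class of the reduced regular representation, which is $(p-1)!\,t^{p-1} = -t^{p-1}$.
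\end{proof}

Next we let $BC_p$ translate the Tate construction. The multiplication of $BC_p$ gives a map of $R$-algebras
\[ R^{BC_p} \ra (R^{BC_p})^{BC_p} \ra (R^{tC_p})^{BC_p}. \]
The image of $t$ restricts to the unit $t$ at the basepoint. As $BC_p$ is connected, it is itself a unit. So the map extends uniquely to a map of $R$-algebras
\[ \theta: R^{tC_p} \ra (R^{tC_p})^{BC_p}, \]
which is natural in $R$ and is the identity at the basepoint. The adjoint of $\theta \circ \varphi$ is a natural ring map
\[ g_R: BC_p \otimes R \ra R^{tC_p} \]
whose restriction to the basepoint is $\varphi$.

\begin{lem}\label{lem:tinv}
The map $g_k$ sends the B\"okstedt class of the generating loop of $BC_p$ to a unit multiple of $t^{-1}$.
\end{lem}

\begin{proof}
Restricting $\theta$ to the generating loop gives a map of $k$-algebras
\[ k^{tC_p} \ra (k^{tC_p})^{S^1} \simeq k^{tC_p} \sma DS^1, \qquad DS^1 = F(S^1_+,\Sph). \]
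The homotopy ring of the target is a square-zero extension on a class $e$ of degree $-1$. Since $x$ and $t$ are primitive in $H^*(BC_p)$, this map sends $x$ to $x + e$ and $t$ to $t$. Its $e$-component is therefore a $k$-linear map $\sigma': \Sigma k^{tC_p} \to k^{tC_p}$ with $\sigma'(xt^{-1}) = \pm t^{-1}$.

Let $g: L(S^1) \to k^{tC_p}$ be the restriction of $g_k$. By its definition as an adjoint, $g_* \sigma = \pm\sigma'_* \varphi_*$ on $H_* k$. Using \eqref{eq:bok} and \eqref{eq:bockstein},
\[ g(\mu) = \lambda g_* \sigma \bar\tau_0 = \pm\lambda \sigma'_* \varphi_* \bar\tau_0 = \pm\sigma' \lambda \varphi_* \bar\tau_0 = \pm c\, t^{-1}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:indep}.]
Suppose there are $n$ loops. A dual family of classes in $H^1(X)$ gives a map $X \to (BC_p)^n$ that carries them to the standard loops. So we may assume that $X = (BC_p)^n$. We use induction on $n$, the case $n = 0$ being trivial.

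Take $R = L((BC_p)^{n-1})$, so that $\mu_1,\ldots,\mu_{n-1}$ are algebraically independent in $R_*$, and consider
\[ g_R: L((BC_p)^n) \simeq BC_p \otimes R \ra R^{tC_p}. \]
For $i < n$, it sends $\mu_i$ to $\varphi(\mu_i)$. By naturality along $k \to R$ and Lemma \ref{lem:tinv}, it sends $\mu_n$ to a unit multiple of $t^{-1}$. By Lemma \ref{lem:leading}, the image of the monomial $\mu_1^{a_1} \cdots \mu_n^{a_n}$ has as its leading term a unit multiple of
\[ \mu_1^{pa_1} \cdots \mu_{n-1}^{pa_{n-1}} \; t^{(p-1)(a_1 + \ldots + a_{n-1}) - a_n}. \]
These leading terms are linearly independent, and hence so are the monomials.
\end{proof}

\section{Review of even ring spectra and Wilson spaces.}\label{sec:review}

We now gather the facts needed for Theorem \ref{thm:height}. A spectrum is \emph{even} if its odd homotopy groups vanish. We say that a graded $\F_p$-algebra is \emph{even polynomial} if it is polynomial on generators of positive even degree, with finitely many in each degree.

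\begin{thm}[Wilson \cite{wilson}; see also \cite{rw}]\label{thm:wilson}
For $i \geq 2$, the Pontryagin ring $H_*(\Omega^\infty \Sigma^i MU)$ is even polynomial when $i$ is even, and is exterior on odd-degree generators when $i$ is odd.
\end{thm}

By a \emph{Wilson space} we mean an infinite loop space
\[ W = \Omega^\infty \bigvee_j \Sigma^{2i_j} MU, \]
where the $i_j$ are positive and each value occurs finitely often. Then $H_* W$ and $H_* B^2 W$ are even polynomial, and $H_* BW$ is exterior on odd-degree generators. We write $\Sph[W] = \Sigma^\infty_+ W$ and $k[W] = k \sma \Sph[W]$. The following use of these spaces comes from \cite{hrw}.

\begin{lem}\label{lem:hit}
Let $R$ be an even ring spectrum and let $y_j \in R_*$ be classes of positive even degree, finitely many in each degree. There is a Wilson space $W$ and a ring map $\Sph[W] \to R$ whose image on homotopy groups contains all the $y_j$.
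\end{lem}

\begin{proof}
For a connective spectrum $w$, ring maps $\Sph[\Omega^\infty w] \to R$ correspond to maps of spectra $w \to \gl_1 R$ \cite{abghr}. We regard $y_j$ as a homotopy class of $\gl_1 R$. Since $\gl_1 R$ is even and $MU$ has only even cells, this class extends over $\Sigma^{|y_j|} MU$. We take the wedge of these extensions. The bottom sphere of the $j$th summand gives a class in $\pi_* \Sph[W]$ that maps to $y_j$.
\end{proof}

We will also use Borel's structure theorem, in the following form \cite[7.11]{mm}. A connected commutative Hopf algebra of finite type over $\F_p$, concentrated in even degrees and without nilpotent elements, is even polynomial.

Next, suppose that $A$ is an even ring spectrum with an action of $T^n$. The homotopy fixed point spectral sequence is concentrated in even degrees, so it collapses. Hence $A^{hT^n}$ is even, and its homotopy ring has a multiplicative filtration, complete in each degree, with associated graded ring
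\begin{equation}\label{eq:gr}
A_*[t_1,\ldots,t_n], \qquad |t_i| = -2.
\end{equation}
In particular, $\pi_* A^{hT^n} \to A_*$ is surjective. The quotient that retains only the constant and linear terms in the $t_i$ is the homotopy of the limit $A^{(1)}$ of $A$ over the $2$-skeleton of $BT^n$. This lies in a cofiber sequence
\begin{equation}\label{eq:first}
\xymatrix{ A^{(1)} \ar[r] & A \ar[r]^-{(\sigma_i)} & \bigvee_{i=1}^n \Sigma^{-1} A \ar[r] & \Sigma A^{(1)}, }
\end{equation}
whose last map takes $(c_i)$ to $\pm\sum c_i t_i$. Here $\sigma_i$ is the reduced component of the ring map $A \to A \sma DS^1$ given by the action of the $i$th circle. Since $DS^1$ is a square-zero extension as an associative ring \cite{laz,mal}, $\sigma_i$ acts on $H_* A$ as a derivation.

Finally, we recall some facts about the classes $v_0 = p, v_1, v_2, \ldots$ in $BP_*$ \cite[Ch. 4]{green}. Every $p$-local even ring spectrum $R$ receives a homotopy ring map from $BP$. The class $v_j$ has zero Hurewicz image in mod $p$ homology, and it is detected by the Milnor primitive $Q_j$. That is, $Q_j$ is nonzero on the generator of $H^0$ of the mapping cone
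\[ Z_j = BP \cup_{v_j} e^{2p^j - 1}. \]

\begin{lem}\label{lem:morava}
If $v_0,\ldots,v_h$ is a regular sequence in $R_*$, generating a proper ideal, then $K(h)_* R \neq 0$.
\end{lem}

\begin{proof}
The ring $BP_* R$ is free over $R_*$, and the two images of $v_j$ in it agree modulo $(v_0,\ldots,v_{j-1})$. So the classes coming from the factor $BP$ also form a regular sequence and generate a proper ideal. It follows that $B(h) \sma R$ is not contractible, where $B(h) = v_h^{-1} BP/(v_0,\ldots,v_{h-1})$. The spectra $B(h)$ and $K(h)$ have the same Bousfield class \cite[2.1]{rav}.
\end{proof}

\section{Iterated $K$-theory and homotopy fixed points of $L(T^n)$.}\label{sec:height}

The ring $L(T^n)$ is the free ring spectrum with $T^n$-action generated by $k$. So if $A$ has a $T^n$-action, a nonequivariant ring map $k \to A$ extends to an equivariant ring map $L(T^n) \to A$. We write $\mu_1,\ldots,\mu_n \in A_2$ for the images of the B\"okstedt classes of the coordinate circles.

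\begin{prop}\label{prop:even}
For every $n \geq 0$ there is a ring spectrum $A(n)$ with $T^n$-action, and an equivariant ring map $L(T^n) \to A(n)$, such that $\pi_* A(n)$ is even polynomial on a set of generators that includes $\mu_1,\ldots,\mu_n$.
\end{prop}

\begin{proof}
We take $A(0) = k$. Suppose that $A = A(n-1)$ has been constructed. Lift the polynomial generators $y_j$ of $A_*$ to the even ring $A^{hT^{n-1}}$ and apply Lemma \ref{lem:hit}. This gives a Wilson space $W$ and a $T^{n-1}$-equivariant ring map $\Sph[W] \to A$, with trivial action on the source, whose image contains the $y_j$. We define
\[ A(n) = THH(A/\Sph[W]) = (S^1 \otimes A) \sma_{S^1 \otimes \Sph[W]} \Sph[W]. \]
It has an action of $T^{n-1} \times S^1$, and receives an equivariant map from $S^1 \otimes L(T^{n-1}) \simeq L(T^n)$.

To compute its homotopy we forget the action, and regard $A$ as a $k$-algebra. Then $A(n)$ is an algebra over $A' = A \sma_k L(S^1)$, whose homotopy ring is $A_*[\mu_n]$. Base change along $A' \to A$ turns $A(n)$ into $THH(A/k[W])$. A further base change along $A \to k$ gives
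\[ k \sma_{A'} A(n) \simeq k \sma_E k, \qquad E = k \sma_{k[W]} A. \]
By Lemma \ref{lem:lh}, it is enough to show that $\pi_*(k \sma_E k)$ is even polynomial, for then lifts of its generators are polynomial generators of $\pi_* A(n)$ over $A_*[\mu_n]$.

The map $H_* W \to A_*$ is a surjection of even polynomial algebras. We can therefore write $H_* W = \F_p[y_j,z_l]$, where the $z_l$ map to zero. The augmentation of $A$ induces a map $E \to k \sma_{k[W]} k \simeq k[BW]$. On the $E^2$ terms of the K\"unneth spectral sequences it is the inclusion
\[ \Lambda(sz_l) \subset \Lambda(sy_j, sz_l), \]
where $s$ denotes suspension. Both spectral sequences collapse, since they are generated in filtration one. Odd-degree classes square to zero in $H_* BW$, even when $p = 2$, by Theorem \ref{thm:wilson}. So $E_* \to H_* BW$ is this same inclusion of exterior algebras.

We repeat the argument for the induced map $k \sma_E k \to k[B^2 W]$. On $E^2$ terms it is the inclusion
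\[ \Gamma(s^2 z_l) \subset \Gamma(s^2 y_j, s^2 z_l), \]
and both spectral sequences collapse because they are concentrated in even total degrees. Thus $\pi_*(k \sma_E k)$ is a subring of the even polynomial algebra $H_* B^2 W$. It is also a Hopf algebra, since $k \sma_E k$ is a suspension in augmented $k$-algebras. By Borel's theorem it is even polynomial.
\end{proof}

For the rest of this section we put $A = A(n)$ and $R = A^{hT^n}$. The ring $R$ is even and $p$-local, so we may choose a homotopy ring map $u: BP \to R$. In the associated graded ring \eqref{eq:gr} we have the Rognes classes
\[ \rho_j = \sum_{i=1}^n \mu_i^{p^j} t_i, \qquad j \geq 0. \]

\begin{prop}\label{prop:rognes}
The class $v_j \in R_*$ has no constant term. Its linear term is
\[ a_j \rho_j + a_{j-1}\rho_{j-1} + \ldots + a_0 \rho_0 \]
for some $a_j \in \F_p^\times$ and $a_0,\ldots,a_{j-1} \in A_*$.
\end{prop}

\begin{proof}
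Since $A$ is a $k$-module, its Hurewicz map is injective, and so $v_j$ vanishes in $A_*$. The composite $BP \to R \to A$ therefore extends to a map $\tilde u: Z_j \to A$. We complete this to a map of cofiber sequences into \eqref{eq:first}:
\[ \xymatrix{
BP \ar[r] \ar[d]^-u & Z_j \ar[r] \ar[d]^-{\tilde u} & S^{2p^j-1} \ar[r]^-{\pm\Sigma v_j} \ar[d]^-{(c_i)} & \Sigma BP \ar[d]^-{\Sigma u} \\
A^{(1)} \ar[r] & A \ar[r]^-{(\sigma_i)} & \bigvee_{i=1}^n \Sigma^{-1} A \ar[r] & \Sigma A^{(1)}
} \]
By the right-hand square, the linear term of $v_j$ is $\pm\sum c_i t_i$. Let $\zeta \in H_{2p^j-1}(Z_j)$ be the class that maps to the fundamental class of the sphere. By the middle square,
\[ c_i = \lambda \sigma_i (\tilde u_* \zeta). \]

As a ring, $H_* A \cong H_* k \otimes A_*$. The map $\lambda$ is the ring homomorphism which is the augmentation on $H_* k$ and the identity on $A_*$. Since $A_*$ is even, the odd-degree class $\tilde u_* \zeta$ can be written as
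\[ \tilde u_* \zeta = \sum_{l=0}^j \bar\tau_l \, w_l, \qquad w_l \in H_* A. \]
The coefficient $w_j$ lies in $\F_p$. It is nonzero, because the composite $Z_j \to A \to k$ generates $H^0(Z_j)$, the operation $Q_j$ is nonzero on this generator, and $Q_j$ pairs trivially with the decomposables of $H_* k$.

Applying the $i$th map $L(S^1) \to A$ to \eqref{eq:bok} gives $\sigma_i \bar\tau_l = \mu_i^{p^l}$. As $\sigma_i$ is a derivation and $\lambda(\bar\tau_l) = 0$, we conclude that
\[ c_i = \sum_{l=0}^j \mu_i^{p^l} \lambda(w_l). \]
The coefficients $\lambda(w_l)$ do not depend on $i$, so we may take $a_l = \pm\lambda(w_l)$.
\end{proof}

\begin{prop}\label{prop:regular}
The classes $v_0,\ldots,v_{n-1}$ form a regular sequence in $R_*$ and generate a proper ideal.
\end{prop}

\begin{proof}
We first consider $\rho_0,\ldots,\rho_{n-1}$ in the ring $\F_p[\mu_1,\ldots,\mu_n,t_1,\ldots,t_n]$, and bound the dimension of their zero set over $\overline{\F}_p$. For fixed values of the $\mu_i$, they are linear equations in the $t_i$, with coefficients the Moore matrix $(\mu_i^{p^j})$. The rank $r$ of this matrix is the dimension of the $\F_p$-span of the $\mu_i$. The points with a given value of $r$ lie in a finite union of $r$-dimensional linear subspaces, and over each such point the solutions form a space of dimension $n-r$. So the zero set has dimension at most $n$. The $n$ polynomials $\rho_j$ are homogeneous for the usual grading on $2n$ variables, and it follows that they form a regular sequence.

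By Proposition \ref{prop:even}, the ring \eqref{eq:gr} is a polynomial extension of this one, so the sequence remains regular there. By Proposition \ref{prop:rognes}, the leading terms of $v_0,\ldots,v_{n-1}$ are then a regular sequence as well.

If the leading term of an element $v$ in a complete filtered ring is not a zero divisor, then neither is $v$. Moreover, the quotient by $v$ is complete, and its associated graded ring is the quotient by the leading term. Applying this $n$ times shows that $v_0,\ldots,v_{n-1}$ is regular in $R_*$. The ideal is proper because it maps to zero in $A_*$.
\end{proof}

Lemma \ref{lem:morava} now gives $K(h)_* R \neq 0$ for $0 \leq h \leq n-1$. Since there is a ring map $L(T^n)^{hT^n} \to R$, we deduce
\[ K(h)_*\big(L(T^n)^{hT^n}\big) \neq 0 \qquad \textup{for } 0 \leq h \leq n-1. \]
This already implies Corollary \ref{cor:powers}. If some power of $v_{n-1}$ mapped to zero, then the unit of the ring $K(n-1)_*(L(T^n)^{hT^n})$ would be zero.

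The vanishing half of Theorem \ref{thm:height} follows from known results on $K$-theory. The trace $K(B) \to THH(B)^{hS^1}$ is a natural map of ring spectra \cite{bgt}. Suppose we have a ring map $K^{(n-1)}(\F_p) \to L(T^{n-1})^{hT^{n-1}}$. We regard it as an equivariant map into $L(T^{n-1})$, with trivial action on the source, and apply $THH(-)^{hS^1}$. This gives the next map
\[ K^{(n)}(\F_p) \ra THH\big(K^{(n-1)}(\F_p)\big)^{hS^1} \ra L(T^n)^{hT^n}. \]

By Quillen's calculation \cite{quillen}, the $p$-completion of $K(\F_p)$ is $H\mathbb Z_p$, so the telescopic localization $L_{T(h)} K(\F_p)$ vanishes for all $h \geq 1$. Clausen, Mathew, Naumann and Noel proved that if $B$ is an $E_\infty$ ring with $L_{T(h)} B = 0$, then $L_{T(h+1)} K(B) = 0$ \cite{cmnn}. Hence $K^{(n)}(\F_p)$ is $T(h)$-acyclic, and therefore $K(h)$-acyclic, for every $h \geq n$. The same holds for any algebra over it, and in particular for $L(T^n)^{hT^n}$. This completes the proof of Theorem \ref{thm:height}.

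\end{document}
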